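\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Cinf}{C^{\infty}(M)}
\newcommand{\X}{\mathfrak{X}(M)}
\newcommand{\Diff}{\mathrm{Diff}_0(M)}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\mathrm{e}}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\ad}{ad}

\title{The Holonomy of Differential Constraints:\\ An Exact Chow--Rashevsky Theorem for Diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

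\begin{document}
\maketitle

\begin{abstract}
We prove an exact Chow--Rashevsky theorem for control systems on the diffeomorphism group of a closed connected manifold whose admissible velocities are the values of linear differential operators, such as the gradient. If the system can steer any point to any other, then the flow of every element of the Lie algebra generated by the admissible fields is reached exactly. If, in addition, no foliation is preserved locally, the reachable set is one of four classical groups: the identity component of the diffeomorphism group, a contact group, an exact volume-preserving group, or a Hamiltonian group. Moreover, every diffeomorphism isotopic to the identity is a finite composition of flows of admissible fields if and only if the system is approximately controllable, and if and only if the finite-dimensional system that it induces on the frame bundle is controllable. As an application, on every closed connected sub-Riemannian manifold, every diffeomorphism isotopic to the identity is a finite composition of optimal mass transport maps.
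\end{abstract}

\noindent\textbf{Keywords:} Optimal Mass Transport, Chow--Rashevsky Theorem, Group of Diffeomorphisms.

\section{Introduction}

Let $M$ be a compact, connected manifold without boundary, equipped with a Riemannian or sub-Riemannian distance $d$. An Optimal Mass Transport (OMT) map between probability measures $\nu_1$ and $\nu_2$ is a minimizer of
\[
\varphi\longmapsto \frac12\int_M d\bigl(x,\varphi(x)\bigr)^2\,\mathrm{d}\nu_1(x)
\]
among the maps that push $\nu_1$ to $\nu_2$. In the Riemannian case, the minimizer is the exponential of a gradient \cite{McCann}, and a smooth displacement interpolation is the flow of a time-varying gradient field. Concatenating such interpolations gives trajectories of
\begin{align}\label{eq:grad}
\dot\varphi=\grad\phi_t\circ\varphi,\qquad \varphi(0)=\mathrm{id},
\end{align}
in $\Diff$, the identity component of the diffeomorphism group. The endpoints that preserve $\nu_1$ form the holonomy group of Otto's bundle \cite{Otto}. For linear maps, Ballantine's theorem says that everything is reached: a real matrix with positive determinant is a product of five symmetric positive definite ones \cite{Ballantine}.

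Abdelgalil and Georgiou \cite{AG1} proved that brackets of gradient fields span all vector fields, also for the horizontal gradient of a sub-Riemannian structure, and deduced that \eqref{eq:grad} is approximately controllable. In \cite{AG2}, they obtained exact factorization into OMT maps in the Riemannian case. For sub-Riemannian OMT maps, even density is left open in \cite{AG1}. That paper also names the general obstacle. No Chow--Rashevsky theorem is available to turn brackets into exact motions on $\Diff$, and the exact results of \cite{AC,AT} require the admissible fields to form a module over $\Cinf$, which gradients do not.

Our purpose is to supply such a theorem. The only property of the gradient that we retain is that it is a differential operator. Thus, we fix any family $\cD$ of linear differential operators $\Cinf\to\X$ of bounded order, and consider
\begin{align}\label{eq:system}
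\dot\varphi=(Du_t)\circ\varphi,\qquad D\in\cD,
\end{align}
where the control consists of the function $u_t$ and of finitely many switchings of $D$. Modules of vector fields are the case of order zero. Gradients of any signature, horizontal gradients, and Hamiltonian and contact fields have order one. We shall prove the following (see Theorems \ref{thm:chow} and \ref{thm:cartan}):
\begin{quote}
Suppose that \eqref{eq:system} can carry any point of $M$ to any other. Then the flow of every element of the Lie algebra generated by the fields $Du$ is reached exactly. If no foliation is preserved locally, then the reachable set is $\Diff$, a contact group, an exact volume-preserving group, or a Hamiltonian group.
\end{quote}
For the full group we obtain a necessary and sufficient condition that is finite-dimensional (Corollary \ref{cor:criterion}). Every element of $\Diff$ is a finite composition of flows $\e^{Du}$ precisely when one particle, together with its Jacobian matrix, can be controlled. Approximate controllability is equivalent to both properties. In this sense the linear theory implies the smooth one. Finally, Theorem \ref{thm:OMT} settles the sub-Riemannian question of \cite{AG1}, with exact factorization in place of density.

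\subsection*{Note on bibliography}
The general versions of the Chow--Rashevsky theorem in infinite dimensions, such as \cite{KM}, give dense reachable sets. So do the results for gradients in \cite{AG1,KMP} and for volume-preserving systems in \cite{AK}. The closest exact results are the theorem of Agrachev and Caponigro \cite{AC}, the Riemannian factorization \cite{AG2}, and Gromov's maximality theorem for symplectic diffeomorphisms \cite[Section 3.4.4]{Gromov}. Each treats one type of constraint. The qualitative conclusions of all three are recovered below.

Several ideas are borrowed. Inverting an underdetermined linearization by a differential operator, and then applying the Nash--Moser theorem, is Gromov's method \cite[Section 2.3.8]{Gromov}. Linearizing along a nontrivial loop is Coron's return method \cite{Coron}. Variations transported by the flow appear in the linearization of OMT maps in \cite{AG2}. Enlarging the admissible fields by conjugation comes from the orbit theorem \cite{Sussmann}. The local part of Proposition \ref{prop:absorb} is an irreducibility statement of the kind proved by Rudakov \cite{Rudakov}, and our proof of it uses identities in the spirit of the absorption identity of \cite{AG1}.

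\section{Preliminaries}

Throughout, $M$ is smooth, compact, connected, without boundary, and of dimension $n\geq1$. The group $\Diff$ carries the $C^\infty$-topology, $\e^X$ is the time-one map of $X\in\X$, and $g_*$, $g^*$ denote pushforward and pullback by a diffeomorphism $g$. If a diffeomorphism $\Phi$ depends on a parameter, and a prime denotes the derivative in that parameter, we call $Y=\Phi^*(\Phi'\circ\Phi^{-1})$ its \emph{body variation}. Then $(\Phi^*b)'=\cL_Y\Phi^*b$ for any fixed tensor or differential operator $b$. For the flow $\Phi_t$ of a field $X_t$,
\begin{align}\label{eq:variation}
\Phi_t^*(\Phi_t'\circ\Phi_t^{-1})=\int_0^t\Phi_\sigma^*X_\sigma'\,\mathrm{d}\sigma .
\end{align}

An \emph{operator} is a linear differential operator $\Cinf\to\X$, unless another domain is specified. In a chart, an operator of order at most $k$ has a unique expression $Pu=\sum_{|\beta|\leq k}\partial^\beta(u\,p_\beta)$ with $\R^n$-valued coefficients. We write $P\circ f$ for $u\mapsto P(fu)$. This multiplies every $p_\beta$ by $f$, and with this module structure the operators of order at most $k$ are the sections of a vector bundle $E^k\to M$. The formula $P\delta_x=\sum p_\beta(x)\partial^\beta\delta_x$ identifies $E^k_x$, up to the normalization of $\delta_x$, with the distributional vector fields of order at most $k$ supported at $x$. A diffeomorphism acts by $g_*P:=g_*\circ P\circ g^*$, which is an automorphism of $E^k$ covering $g$. The corresponding Lie derivative is
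\[
\cL_XP=\ad_X\circ P-P\circ X .
\]
The map $\Gamma P:=P(1)\in\X$ is equivariant, and $\Gamma(P\circ f)=Pf$.

We shall repeatedly use the following observation. A family of subspaces of the fibers of a vector bundle is a smooth subbundle if it is spanned by the values of smooth local sections and is permuted by a group of automorphisms that is transitive on $M$. Indeed, its rank is constant.

A \emph{system} is a family $\cD$ of operators of order at most $r$, for some $r$. The fields $Du$, with $D\in\cD$ and $u\in\Cinf$, are \emph{admissible}. The \emph{reachable group} $\cR$ consists of the finite compositions of time-one maps of fields $Du_t$, with $u\in C^\infty([0,1]\times M)$. It is a group because controls can be run backward. We put
\[
\fg:=\operatorname{span}_{\R}\{g_*(Du)~|~g\in\cR,\ D\in\cD,\ u\in\Cinf\}.
\]
The system is \emph{transitive} if $\cR$ is transitive on $M$. It is \emph{primitive} if it is transitive and no non-empty open set carries a foliation, with leaves of dimension strictly between $0$ and $n$, that is preserved by every field in $\fg$.

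A \emph{twisted} form is a form with values in a flat real line bundle $\Lambda$, that is, a family of local forms that differ on overlaps by constant factors. On a simply connected manifold it is an ordinary form. A field preserves it if it preserves each local form. There are four \emph{classical structures}, each with a differential operator $\Theta$ from the sections of a vector bundle to $\X$:
\begin{itemize}
\item[(a)] no structure, and $\Theta$ the identity of $\X$;
\item[(b)] a contact structure $\xi$, $n\geq3$, and $\Theta h=X_h$ the contact field with Hamiltonian $h\in C^\infty(TM/\xi)$;
\item[(c)] a twisted volume form $\mu$, $n\geq3$, and $\iota_{\Theta\beta}\mu=\mathrm{d}\beta$ for twisted $(n-2)$-forms $\beta$;
\item[(d)] a twisted symplectic form $\omega$, and $\Theta Y=X_{\Div Y}$ for $Y\in C^\infty(TM\otimes\Lambda)$, where $\iota_{X_h}\omega=\mathrm{d}h$ and the divergence is that of the Liouville measure.
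\end{itemize}
The associated \emph{classical group} consists of the time-one maps of the fields $\Theta\beta_t$, with $\beta_t$ smooth in $t$. In (a) and (b) it is the identity component of the group preserving the structure. In (c) and (d) it consists of the time-one maps of the fields $X_t$ for which $\iota_{X_t}\mu$, respectively $\iota_{X_t}\omega$, is exact. This follows from Hodge theory. In (d), one also uses that $\Div$ is onto when the flat bundle $\Lambda$ is nontrivial, and is onto modulo constants, whose Hamiltonian fields vanish, when $\Lambda$ is trivial.

We rely on three classical results.

\smallskip\noindent\emph{The Nash--Moser theorem} \cite[Part III, Theorem 1.1.3]{Hamilton}. A smooth tame map from an open subset of a tame Fr\'echet space to a tame Fr\'echet space is locally surjective if its derivative has a smooth tame family of right inverses. Spaces of smooth sections over closed manifolds, closed balls, and their products with intervals are tame. Linear and nonlinear differential operators, restriction, Seeley's extension operator \cite{Seeley}, integration in a parameter, and composition and inversion of diffeomorphisms are smooth tame \cite[Part II]{Hamilton}. So is the passage from a vector field to its flow, by Gronwall's inequality and interpolation. All maps to which we apply the theorem, and all their right inverses, are built from these operations.

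\smallskip\noindent\emph{Cartan's classification}, in its real form \cite{Guillemin,Shnider,MT}. Let $L$ be a closed, infinite-dimensional Lie algebra of formal vector fields on $\R^n$ whose values at $0$ span $\R^n$. Suppose that $L_0=\{X\in L~|~X(0)=0\}$ is a maximal subalgebra. After a formal change of coordinates, either all elements of $L$ preserve a constant complex structure, or $L$ is one of the following: all formal fields; all those preserving the standard contact structure; all those preserving the standard volume or symplectic form; all those whose Lie derivative of that form is a constant multiple of it.

\smallskip\noindent\emph{Simplicity and fragmentation} \cite{Thurston,Banyaga}. For an open ball $U$, the group $\mathrm{Diff}_{c,0}(U)$ of endpoints of compactly supported isotopies is simple. If such balls cover $M$, their groups generate $\Diff$.

\section{Main Results}

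Our first result shows that the Lie algebra of a transitive system is itself the image of finitely many operators.

\begin{proposition}\label{prop:bundle}
Let the system be transitive. There are an $\cR$-invariant subbundle $V\subset E^r$ and operators $P_i=g_{i*}D_i$, with $g_i\in\cR$, $D_i\in\cD$ and $1\leq i\leq s$, that span every fiber of $V$. With $\cV:=C^\infty(V)$,
\[
\fg=\Gamma\cV=\Bigl\{\sum_{i=1}^sP_if_i~\Big|~f_i\in\Cinf\Bigr\}.
\]
Moreover, $\fg$ is a Lie algebra, $\cL_X\cV\subset\cV$ for $X\in\fg$, and the values of $\fg$ span $TM$.
\end{proposition}

\begin{proof}
Let $V_x$ be the span of the values at $x$ of all operators $g_*D$, with $g\in\cR$ and $D\in\cD$. These spaces are permuted by $\cR$, so they form a subbundle, and by compactness finitely many of the operators span it. Every section of $V$ is of the form $\sum P_i\circ f_i$, which gives the formula for $\fg$.

The flow of $P_iu_t$ is the conjugate by $g_i$ of the flow of $D_ig_i^*u_t$. It therefore lies in $\cR$ and preserves $V$. Differentiating, $\cL_X\cV\subset\cV$ for $X=P_if$, and by linearity for all $X\in\fg$. Since $[X,\Gamma b]=\Gamma\cL_Xb$, the space $\fg$ is a Lie algebra. Its values form an involutive distribution of constant rank, and each orbit of $\cR$ lies in a leaf. Hence that distribution is $TM$.
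\end{proof}

We now prove the Chow--Rashevsky theorem. The map $\Gamma$ need not have a tame right inverse, so we work in $\cV$ rather than in $\fg$. The bracket that $\cV$ inherits is not skew-symmetric, and an extra unknown will absorb its symmetric part.

\begin{theorem}\label{thm:chow}
Let the system be transitive. For all $f_1,\dots,f_s\in C^\infty([0,1]\times M)$, the time-one map of $\sum_iP_if_{i,t}$ belongs to $\cR$. In particular, $\e^X\in\cR$ for every $X$ in the Lie algebra generated by the admissible fields.
\end{theorem}

\begin{proof}
Let $\mathcal U:=\prod_{i=1}^sC^\infty([i-1,i]\times M)$, and put $P_t:=P_i$ on the $i$-th interval. For $u\in\mathcal U$, let $\Phi_t\in\cR$, $0\leq t\leq s$, be the flow of $P_tu_t$. For $v\in\mathcal U$, define
\[
b_v(t):=\Phi_t^*(P_t\circ v_t)\in\cV,\qquad \theta_u(v):=\int_0^sb_v(t)\,\mathrm{d}t .
\]
Thus $\theta$ is a $\cV$-valued one-form on $\mathcal U$. By \eqref{eq:variation}, the body variation of $\Phi_t$ in the direction $v$ is $\Gamma\int_0^tb_v$. In particular, that of $\Phi_s$ is $\Gamma\theta_u(v)$.

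\emph{A right inverse of $\theta_u$.} Given functions $f_1,\dots,f_s$ on $M$, choose
\begin{align}\label{eq:transported}
v_t=\Phi_{t*}f_i,\qquad t\in[i-1,i].
\end{align}
Then
\[
\theta_u(v)=\sum_{i=1}^s\bar P_i(u)\circ f_i,\qquad \bar P_i(u):=\int_{i-1}^i\Phi_t^*P_i\,\mathrm{d}t .
\]
The operators $\bar P_i(u)$ are sections of $V$, because $V$ is $\cR$-invariant, and $\bar P_i(0)=P_i$. For $u$ in a neighborhood $\mathcal O$ of $0$, they therefore define a surjective bundle map $\bar P:M\times\R^s\to V$. Fix a metric on $V$. For $K\in\cV$, take $f=\bar P^{\top}(\bar P\bar P^{\top})^{-1}K$ in \eqref{eq:transported}. This defines a smooth tame family of right inverses $\theta_u^\dagger:\cV\to\mathcal U$.

\emph{The structure equation.} For $a,b\in\cV$, put $a\cdot b:=\cL_{\Gamma a}b\in\cV$, so that $\Gamma(a\cdot b)=[\Gamma a,\Gamma b]$. This product is a bilinear differential operator. Let $\mathcal W$ be the space of sections of the exterior tensor product $V\boxtimes V$ over $M\times M$. There is then a tame linear map $B$ on $\mathcal W$, namely a differential operator followed by restriction to the diagonal, such that
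\[
B(a\boxtimes b)=a\cdot b+b\cdot a .
\]
Finite sums of elements $a\boxtimes b$ are dense in $\mathcal W$. Hence $B$ takes values in $\cV$, and $\Gamma B=0$.

The derivative of $b_w(t)$ with respect to $u$ in the direction $v$ is $\bigl(\int_0^tb_v\bigr)\cdot b_w(t)$. Consequently,
\begin{align}
\mathrm{d}\theta_u(v,w)&=\iint_{\sigma<t}\bigl(b_v(\sigma)\cdot b_w(t)-b_w(\sigma)\cdot b_v(t)\bigr)\,\mathrm{d}\sigma\,\mathrm{d}t\nonumber\\
&=\theta_u(v)\cdot\theta_u(w)-B\,\Omega_u(v,w),\label{eq:structure}
\end{align}
where $\Omega_u(v,w):=\iint_{\sigma<t}b_w(\sigma)\boxtimes b_v(t)\,\mathrm{d}\sigma\,\mathrm{d}t$.

\emph{Lifting paths.} Consider smooth paths $u:[0,1]\to\mathcal O$ with $u(0)=0$, and smooth paths $\kappa:[0,1]\to\mathcal W$. Denote their parameter by $\tau$, and set
\[
F(u):=\theta_u(\partial_\tau u),\qquad \mathcal F(u,\kappa):=F(u)+B\kappa\in C^\infty([0,1],\cV).
\]
The map $\mathcal F$ is smooth tame and $\mathcal F(0,0)=0$. Write $\Psi_\tau\in\cR$ for the endpoint $\Phi_s$ of the control $u(\tau)$. Then $\Psi_0=\mathrm{id}$, and the body variation of $\Psi_\tau$ in $\tau$ is $\Gamma F(u)=\Gamma\mathcal F(u,\kappa)$.

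Let $(v,\lambda)$ be a variation of $(u,\kappa)$, and let $K:=\theta_u(v)$. By \eqref{eq:structure}, the derivative of $\mathcal F$ in this direction is
\[
\partial_\tau K-\mathrm{d}\theta_u(\partial_\tau u,v)+B\lambda
=\partial_\tau K-F(u)\cdot K+B\bigl(\Omega_u(\partial_\tau u,v)+\lambda\bigr).
\]
Given $Z\in C^\infty([0,1],\cV)$, choose
\[
K(\tau):=\Psi_\tau^*\int_0^\tau\Psi_{\sigma*}Z(\sigma)\,\mathrm{d}\sigma,\qquad v:=\theta_u^\dagger K,\qquad \lambda:=-\Omega_u(\partial_\tau u,v).
\]
Then $v(0)=0$ and $\partial_\tau K=F(u)\cdot K+Z$, so the derivative equals $Z$. This is a smooth tame family of right inverses.

By the Nash--Moser theorem, every $Z$ in a neighborhood of $0$ equals $\mathcal F(u,\kappa)$ for some $(u,\kappa)$. The body variation of $\Psi_\tau$ is then $\Gamma Z(\tau)$, which says that $\Psi_\tau^{-1}$ is the flow of $-\Gamma Z(\tau)$. This proves the theorem when the path $\sum_iP_i\circ f_{i,t}$ is small. An arbitrary path $Z$ is the concatenation of the paths $\tau\mapsto N^{-1}Z((j+\tau)/N)$, $0\leq j<N$, and these tend to zero in the $C^\infty$-topology, uniformly in $j$, as $N\to\infty$. The last assertion follows from Proposition \ref{prop:bundle}.
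\end{proof}

\begin{remark}
Theorem \ref{thm:chow} shows that using several operators simultaneously does not enlarge $\cR$. It therefore also covers an operator defined on the sections of a vector bundle, by composing it with finitely many generating sections. It is essential that the controls be functions on $M$. With finitely many fixed vector fields and scalar controls, the reachable set lies in a countable union of compact sets, and so is never all of $\Diff$.
\end{remark}

It remains to identify $\fg$. We first do so at the level of jets.

\begin{proposition}\label{prop:jets}
Let the system be primitive. Then $\fg$ preserves a classical structure with the following property: every finite jet, at any point, of a local vector field preserving the structure is the jet of an element of $\fg$.
\end{proposition}

\begin{proof}
Choose $D\in\cD$ and $x\in M$ such that the principal symbol of $D$ at $x$ is nonzero. By transitivity, what we prove at $x$ holds at every point. Let $L$ be the closure of the algebra of Taylor series at $x$ of the fields in $\fg$. Let $\fh\subset\mathfrak{gl}(T_xM)$ consist of the linear parts of the fields in $\fg$ that vanish at $x$. The values of $L$ span $T_xM$ by Proposition \ref{prop:bundle}. Also, $L$ is infinite-dimensional: for a suitable linear function $\ell$, the fields $D(\ell^N)$ vanish at $x$ to distinct finite orders for large $N$.

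We claim that any $\fh$-invariant subspace or tensor at $x$ extends to a $\fg$-invariant one near $x$. Take $X_1,\dots,X_n\in\fg$ forming a basis at $x$. For $y$ near $x$, let $g_y=\e^{t_1X_1}\circ\cdots\circ\e^{t_nX_n}$ be determined by $g_y(x)=y$ with $t$ small, and transport the object by $g_y$. For $X\in\fg$, the path
\[
\tau\longmapsto g_{\e^{\tau X}(y)}^{-1}\circ\e^{\tau X}\circ g_y
\]
starts at the identity and fixes $x$. Its velocity lies in $\fg$, since $\fg$ is $\cR$-invariant and the flows involved belong to $\cR$. Its differential at $x$ thus solves a linear equation with coefficients in $\fh$, and preserves the object. This proves the claim.

Suppose that $L_0\subsetneq L'\subsetneq L$ for a subalgebra $L'$. The values of $L'$ form a proper nonzero $\fh$-invariant subspace, which extends to an invariant distribution $N$. Let $\tilde X,\tilde Y$ be sections of $N$, and let $X,Y\in\fg$ have the same values at $x$. The bracket of $X-\tilde X$ and $Y-\tilde Y$ vanishes at $x$, so
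\[
[\tilde X,\tilde Y](x)=[X,\tilde Y](x)+[\tilde X,Y](x)-[X,Y](x)\in N_x .
\]
Here the last term lies in $N_x$ because the Taylor series of $X$ and $Y$ belong to $L'$. By invariance, $N$ is involutive near $x$, contrary to primitivity. Hence $L_0$ is maximal and Cartan's classification applies. By Borel's lemma, the formal coordinates may be taken smooth.

Two parts of the list are excluded. First, let $J$ be a complex structure. The symbol of $X\mapsto\cL_XJ$ at a real covector $\zeta\neq0$ is, up to sign, $w\mapsto Jw\otimes\zeta-w\otimes(\zeta\circ J)$, which is injective. Thus $\cL_{Du}J(x)\neq0$ for some $u$. Second, suppose that all elements of $L$ have constant divergence. Then $\partial_1\circ\Div\circ P_i=0$ in the ring of differential operators with formal power series coefficients. This ring has no zero divisors, so $\Div\circ P_i=0$, and all elements of $L$ are divergence-free.

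Therefore $L$ is the algebra of all formal fields, or of all those preserving the standard contact structure, volume form, or symplectic form. In the last three cases, $\fh$ fixes a unique hyperplane, respectively a form that is unique up to scale. By the claim, it extends to an invariant object near $x$. Its Taylor series is $L$-invariant and is therefore the standard one. In particular, the hyperplane field is contact at $x$, or the two-form is closed at $x$, and by invariance the same holds nearby. A local field preserving the structure has its Taylor series in $L$, which gives the assertion on jets. Uniqueness allows us to glue the local structures, with constant factors in the case of forms. In dimensions one and two, the contact and volume cases coincide with (a) and (d), respectively.
\end{proof}

The next result passes from jets to an identity between differential operators. We state it for an arbitrary invariant bundle, for use in Theorem \ref{thm:dense}.

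\begin{proposition}\label{prop:absorb}
Let the system be primitive, and let $\Theta$ be the operator of the structure in Proposition \ref{prop:jets}. Let $V'\subset E^k$ be a nonzero $\cR$-invariant subbundle, spanned by operators $A_1,\dots,A_q$ whose values preserve the structure. Then there are scalar-valued linear differential operators $R_i$ such that
\[
\Theta=\sum_{i=1}^qA_i\circ R_i .
\]
\end{proposition}

\begin{proof}
Fix $x$, and write $\delta=\delta_x$. Let $\cM_x\neq0$ be the space of distributional fields $\sum_iA_iT_i$, where the $T_i$ are distributions supported at $x$. For $X\in\fg$,
\[
[X,A_iT]=(\cL_XA_i)T+A_i(XT),
\]
and $\cL_XA_i$ is a section of $V'$. Thus $\cM_x$ is stable under $\ad_X$. A bracket with an element of $\cM_x$ depends only on a finite jet at $x$. By Proposition \ref{prop:jets}, $\cM_x$ is stable under brackets with \emph{all} local fields preserving the structure.

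We claim that $\Theta(\delta\,e)\in\cM_x$ for every section $e$ of the bundle on which $\Theta$ is defined. Use standard coordinates $y$ for the structure, centered at $x$. Note that any nonzero distribution supported at $x$ becomes $\delta$ after multiplication by a suitable monomial and a constant. Fix $0\neq Z\in\cM_x$.

For smooth $f,X,Y$ and $c\in\R$, direct computation gives
\begin{align}\label{eq:double}
\bigl[e^{cf}X,[e^{-cf}Y,Z]\bigr]={}&[X,[Y,Z]]+c\,\bigl([X,Z(f)Y]-X(f)[Y,Z]-[Y,Z](f)\,X\bigr)\nonumber\\
&-c^2Z(f)\bigl(X(f)Y+Y(f)X\bigr).
\end{align}
If $e^{cf}X$ and $e^{-cf}Y$ preserve the structure for all $c$, each coefficient of this polynomial belongs to $\cM_x$.

In case (a), choose $l$ with $Z^l\neq0$, and take $f=y_l$, $X=\partial_l$. The quadratic term gives $Z^l(Y+Y^l\partial_l)\in\cM_x$. The field $Y+Y^l\partial_l$ is arbitrary, so the claim follows.

In case (c), choose $l$ with $Z^l\neq0$ and distinct $i,j\neq l$. Take $f=y_l$, $X=\partial_i$, and $Y=(\partial_ih)\partial_j-(\partial_jh)\partial_i$, with $h$ arbitrary. The fields $e^{cf}X$ and $e^{-cf}Y$ are divergence-free, and the linear term of \eqref{eq:double} is
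\[
(\partial_iT)\,\partial_j-(\partial_jT)\,\partial_i,\qquad T=(\partial_ih)Z^l .
\]
Hence $Z_{ij}:=(\partial_i\delta)\partial_j-(\partial_j\delta)\partial_i\in\cM_x$. The components $i$ and $j$ of $Z_{ij}$ are nonzero, so repeating the argument gives all other pairs of indices. These fields span the space of all $\Theta(\delta\,e)$.

In cases (b) and (d), $Z=X_T$ for a nonzero distribution $T$ supported at $x$. In (d), this follows from the Poincar\'e lemma for currents and the connectedness of a punctured ball. Up to an overall sign, the bracket of Hamiltonians is
\[
\{h,T\}=\pi(\mathrm{d}h,\mathrm{d}T)+h\,S(T)-T\,S(h),
\]
where $\pi$ is the bivector of the structure, $S$ is the Reeb field in (b), and $S=0$ in (d). For a function $f$, put $N_f:=\pi(\mathrm{d}f,\cdot)$. Then $\{e^{cf},\{e^{-cf}h,T\}\}$ is a polynomial in $c$ with quadratic coefficient
\[
-\bigl(N_f-2S(f)\bigr)\Bigl(h\,\bigl(N_f-S(f)\bigr)T\Bigr).
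\]
If $N_f(x)\neq0$, then $(N_f-S(f))T\neq0$, since its order exceeds that of $T$. A suitable $h$ shows that the field with Hamiltonian $(N_f-2S(f))\delta$ belongs to $\cM_x$. By linearity, this holds for all $f$. In (d), linear functions $f$ give the Hamiltonians $\partial_i\delta$, as required. In (b), let the contact form be $\mathrm{d}z-p\cdot\mathrm{d}q$, with $p,q\in\R^m$, and take $f=z$. Then $N_f=p\cdot\partial_p$ and $S(f)=1$, and we obtain the Hamiltonian $-(m+2)\delta$. This proves the claim.

Let $\cM_x^j\subset\cM_x$ be defined by requiring the $T_i$ to have order at most $j$. These spaces are permuted by $\cR$, and they are spanned by the values of the operators $A_i\circ Q$, with $Q$ scalar of order at most $j$. They thus form a subbundle $\cM^j\subset E^{k+j}$. The finite-dimensional spaces $\{\Theta(\delta_x e)\}$ are also permuted by $\cR$, so a single $j$ works in the claim for all $x$. For each section $e$, the operator $u\mapsto\Theta(ue)$ is then a section of $\cM^j$, and hence has the form $\sum_iA_i\circ Q_i$. Finally, write the identity of the domain bundle as $\sum_le_l\otimes\epsilon_l$, with finitely many sections $e_l$ and dual sections $\epsilon_l$, and sum over $l$.
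\end{proof}

With these propositions in hand, we can name the reachable group.

\begin{theorem}\label{thm:cartan}
The reachable group of a primitive system is a classical group. That is, it equals $\Diff$, the identity component of the group of a contact structure, the exact volume-preserving group of a twisted volume form, or the Hamiltonian group of a twisted symplectic form.
\end{theorem}

\begin{proof}
Take the structure given by Proposition \ref{prop:jets}. Proposition \ref{prop:absorb}, with $V'=V$, gives $\Theta\beta_t=\sum_iP_i(R_i\beta_t)$. By Theorem \ref{thm:chow}, $\cR$ contains the classical group.

The reverse inclusion is clear in cases (a) and (b). In (c) and (d), apply a partition of unity to $u$. This writes $Du$ as a sum of fields that preserve the structure and have compact support in balls. Contracting each with $\mu$ or $\omega$ gives a closed form of degree less than $n$ with compact support in a ball. Such a form has a compactly supported primitive. Thus $\iota_{Du}\mu$, respectively $\iota_{Du}\omega$, is exact.
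\end{proof}

So far the controls have depended on time. For the full diffeomorphism group, flows of time-independent fields suffice, and a single operator is enough to upgrade density to equality.

\begin{theorem}\label{thm:dense}
Let $G$ be a dense subgroup of $\Diff$. Suppose that, for some nonzero operator $D$, it contains $\e^{Du}$ for all $u\in\Cinf$. Then $G=\Diff$.
\end{theorem}

\begin{proof}
The variation of $\e^{Du}$ is an integral along the flow. We first find variations for which this integral reduces to its boundary terms.

Let $r$ be the order of $D$. Consider pairs $(u,y)$ for which $X:=Du$ does not vanish at $y$. Let $\rho$ be the largest integer such that, for some such pair, the sections $D,\cL_XD,\dots,\cL_X^{\rho-1}D$ of $E^r$ are independent at $y$. We have $\rho\geq1$, as is seen at a point where the principal symbol of $D$ is nonzero. Call a pair \emph{regular} if it realizes this independence. Regularity is an open condition. On the set of regular points of $u$, maximality gives a unique relation
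\[
\sum_{k=0}^\rho(\cL_X^kD)\circ c_k=0,\qquad c_\rho=1,
\]
whose coefficients are smooth functions of a finite jet of $u$. Substituting $\cL_X^kD=\sum_j\binom kj\ad_X^j\circ D\circ(-X)^{k-j}$ and separating the terms with $j=0$, we obtain
\begin{align}\label{eq:syzygy}
D\circ Q_u=\ad_X\circ W_u,\qquad Q_u:=\sum_{k=0}^\rho(-X)^k\circ c_k ,
\end{align}
where $W_u$ has order at most $r+\rho-1$, and its coefficients are smooth functions of a finite jet of $u$. The symbol of $D\circ Q_u$ shows that $W_u$ is not identically zero. Also, $W_{\varepsilon u}=\varepsilon^{\rho-1}W_u$. Let $f$ have compact support among the regular points. By \eqref{eq:variation} and \eqref{eq:syzygy}, varying $u$ by $Q_uf$ gives $\e^{X}$ the body variation
\begin{align}\label{eq:boundary}
\int_0^1(\e^{tX})^*[X,W_uf]\,\mathrm{d}t=(\e^X)^*W_uf-W_uf .
\end{align}

Let $V'_x$ be the span of the values at $x$ of the operators $g_*W_u$, with $g\in\Diff$ and $(u,g^{-1}(x))$ regular. This is a nonzero $\Diff$-invariant subbundle. Apply Proposition \ref{prop:absorb} to the system of all vector fields. It gives sections $A_j$ of $V'$ and differential operators $R_j$ with $\sum_jA_j\circ R_j=\mathrm{id}_{\X}$.

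Fix $x$, and choose finitely many $(g_i,u_i)$, $1\leq i\leq q$, such that the $g_{i*}W_{u_i}$ span $V'_x$. After scaling $u_i$, we may assume that $\e^{Du_i}$ moves $g_i^{-1}(x)$. These conditions are open, so we may take $g_i\in G$. Choose a coordinate ball $U'$ around $x$ such that, on a neighborhood of $\overline{U'}$, regularity and spanning persist, and such that each $g_i\circ\e^{Du_i}\circ g_i^{-1}$ moves $\overline{U'}$ off itself. Let $U$ be a smaller concentric ball. For small $v=(v_1,\dots,v_q)\in\Cinf^q$, put
\[
k_i:=g_i\circ\e^{-Du_i}\circ\e^{D(u_i+v_i)}\circ g_i^{-1}\in G,\qquad h_i:=k_{i+1}\circ\cdots\circ k_q ,
\]
and consider the smooth tame map
\[
\mathcal E(v):=(k_1\circ\cdots\circ k_q)|_{\overline U}\in C^\infty(\overline U,\R^n).
\]
Let $f_i$ be supported in $U'$, and vary $v_i$ by $Q_{u_i+v_i}(g_i^*h_{i*}f_i)$. The first term of \eqref{eq:boundary} then contributes nothing on $U'$. The body variation of $k_1\circ\cdots\circ k_q$ on $U'$ is therefore
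\[
-\sum_{i=1}^q\tilde W_i(v)f_i,\qquad \tilde W_i(v):=h_i^*g_{i*}W_{u_i+v_i}.
\]
The $\tilde W_i(v)$ are sections of $V'$ and span it on $\overline{U'}$ for small $v$. The pseudo-inverse gives $A_j=\sum_i\tilde W_i(v)\circ c_{ij}(v)$ there. Given a vector field on $\overline U$, extend it by Seeley's operator and a fixed cutoff to a field $Y$ supported in $U'$, and take $f_i=-\sum_jc_{ij}(v)R_jY$. The body variation is then $Y$. This produces a smooth tame family of right inverses of the derivative of $\mathcal E$. By the Nash--Moser theorem, every diffeomorphism sufficiently close to the identity agrees on $\overline U$ with an element of $G$.

Let $G_U:=G\cap\mathrm{Diff}_{c,0}(U)$. This group is nontrivial. Indeed, by density, some element of $G$ moves into $U$ a point where the principal symbol of $D$ is nonzero, and we may conjugate by it the flow of a field $Du\neq0$ supported near that point. If $a\in\mathrm{Diff}_{c,0}(U)$ is close to the identity and $g\in G$ agrees with $a$ on $\overline U$, then $aba^{-1}=gbg^{-1}\in G_U$ for all $b\in G_U$. Such elements $a$ generate $\mathrm{Diff}_{c,0}(U)$. Hence $G_U$ is normal, and simplicity gives $G_U=\mathrm{Diff}_{c,0}(U)$. Since $x$ was arbitrary, fragmentation gives $G=\Diff$.
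\end{proof}

Combining the last two theorems gives the controllability criterion.

\begin{corollary}\label{cor:criterion}
For any system, the following are equivalent:
\begin{itemize}
\item[(i)] every element of $\Diff$ is a finite composition of flows $\e^{Du}$ of admissible fields;
\item[(ii)] $\cR=\Diff$;
\item[(iii)] $\cR$ is dense in $\Diff$;
\item[(iv)] $\cR$ is transitive on a connected component of the frame bundle of $M$.
\end{itemize}
\end{corollary}

\begin{proof}
Clearly (i) implies (ii), and (ii) implies (iii) and (iv). Approximating controls by ones that are piecewise constant in time shows that the group generated by the $\e^{Du}$ is dense in $\cR$. Thus (iii) implies (i), by Theorem \ref{thm:dense}.

Assume (iv). The system is transitive. The lifts of the fields of $\fg$ define an $\cR$-invariant involutive distribution on the component, and each orbit lies in a leaf. Hence they span its tangent spaces, and $\fh=\mathfrak{gl}(T_xM)$ at every $x$. This algebra preserves no proper nonzero subspace and no nonzero volume form. The system is therefore primitive, and only case (a) of Theorem \ref{thm:cartan} is possible.
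\end{proof}

\begin{remark}
By the classical Chow--Rashevsky theorem, (iv) holds if the one-jets of iterated brackets of admissible fields span all one-jets at each point. For the gradient of a metric of any signature, this is the elementary fact that self-adjoint matrices and their commutators span $\mathfrak{gl}(n)$. For a transitive system of order zero, $\fg$ is a $\Cinf$-module spanning $TM$, so $\fg=\X$, and (i) is the theorem of Agrachev and Caponigro \cite{AC}. For the horizontal gradient of a bracket-generating distribution, (iii) is \cite[Theorem 5]{AG1}. Hence finite compositions of horizontal gradient flows exhaust $\Diff$.
\end{remark}

\begin{remark}
Theorem \ref{thm:cartan} also yields maximality theorems for abstract subgroups, with no closure taken. Let $\xi\neq\xi'$ be contact structures on $M$, $n\geq3$. The system formed by their two operators is primitive, preserves no volume form, and preserves no contact structure, since that structure would equal both $\xi$ and $\xi'$. The identity components of the two contact groups therefore generate $\Diff$. Likewise, let $\omega$ and $\omega'$ be symplectic forms that are not constant multiples of one another. Their Hamiltonian groups generate either $\Diff$ or the exact volume-preserving group of $\omega^{n/2}$. Taking $\omega'=g^*\omega$ gives Gromov's maximality theorem \cite[Section 3.4.4]{Gromov}.
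\end{remark}

We now return to optimal transport. Let $H\subseteq TM$ be a bracket-generating distribution with an inner product, $d$ its sub-Riemannian distance, and $\grad_H$ the horizontal gradient. General sub-Riemannian optimal maps have little known regularity \cite{FR}, but only those with small smooth potentials will be needed. Call a diffeomorphism $T$ an \emph{OMT diffeomorphism} if, for every probability measure $\nu$, it is the unique optimal map from $\nu$ to $T_\sharp\nu$ for the cost $\frac12d^2$. The inverse of such a map is again one.

\begin{theorem}\label{thm:OMT}
On a compact, connected sub-Riemannian manifold without boundary, every element of $\Diff$ is a finite composition of OMT diffeomorphisms. The number of factors is bounded on a neighborhood of the identity.
\end{theorem}

\begin{proof}
Let $h(p)=\frac12|p|_H^2$ be the Hamiltonian on $T^*M$. For $\phi$ small in $C^2$ and $t\in[0,1]$, the map $T^\phi_t$ that sends $x$ to the base point of $\e^{t\vec h}(\mathrm{d}\phi(x))$ is a diffeomorphism. By the method of characteristics, the function $\phi_t:=(\phi+t\,h(\mathrm{d}\phi))\circ(T_t^\phi)^{-1}$ solves
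\begin{align}\label{eq:HJ}
\partial_t\phi_t+\tfrac12|\grad_H\phi_t|^2=0,
\end{align}
and $T_t^\phi$ is the flow of $\grad_H\phi_t$. Along any horizontal curve $\gamma:[0,1]\to M$,
\[
\phi_1(\gamma(1))-\phi(\gamma(0))=\frac12\int_0^1\bigl(|\dot\gamma|^2-|\dot\gamma-\grad_H\phi_t|^2\bigr)\,\mathrm{d}t .
\]
Since minimizing curves exist, $\phi_1(y)-\phi(x)\leq\frac12d(x,y)^2$, with equality exactly when $y=T_1^\phi(x)$. Integrating against any transport plan shows that $T^\phi_1$ is an OMT diffeomorphism.

Let $G$ be the group generated by these maps. For any $\phi$, the curve $\varepsilon\mapsto T_1^{\varepsilon\phi}$ is tangent to $\grad_H\phi$ at the identity. The strong Trotter property \cite{Glockner} gives $(T_1^{\phi/N})^{\circ N}\to\e^{\grad_H\phi}$. The flows $\e^{\grad_H\phi}$ generate a dense subgroup of $\Diff$ by \cite[Theorem 5]{AG1}, so $G$ is dense. By Corollary \ref{cor:criterion}, the system $\{\grad_H\}$ has $\cR=\Diff$. Since spanning $V$ is an open condition, the elements $g_i$ in Proposition \ref{prop:bundle} can be taken in $G$.

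We now repeat the proof of Theorem \ref{thm:chow}, using only the controls
\[
u_t=g_{i*}\phi^i_{t-i+1},\qquad t\in[i-1,i],
\]
where $\phi^i_t$ solves \eqref{eq:HJ} with small initial value $\phi^i$. The map $(\phi^1,\dots,\phi^s)\mapsto u$ is smooth tame, and $\Phi_s$ is the composition of the maps $g_i\circ T_1^{\phi^i}\circ g_i^{-1}$. The linearization of \eqref{eq:HJ} is the transport equation of $\grad_H\phi_t$. Varying $\phi^i$ by $\psi$ therefore varies $\phi^i_t$ by $(T_t^{\phi^i})_*\psi$. The choice $\psi=g_i^*(\Phi_{i-1})_*f_i$ produces exactly the variation \eqref{eq:transported}. Hence the pullback of $\theta$ to the space of initial potentials has a smooth tame family of right inverses. It also satisfies the pullback of \eqref{eq:structure}, and these are the only properties used in lifting paths. We conclude that, for all small $Z\in C^\infty([0,1],\cV)$, the time-one map of $\Gamma Z$ is a composition of a fixed number of OMT diffeomorphisms.

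A diffeomorphism close to the identity is the time-one map of a small field $X_\tau$, obtained by geodesic interpolation in an auxiliary Riemannian metric. Proposition \ref{prop:absorb} gives $X_\tau=\Gamma Z(\tau)$ for the small path $Z(\tau)=\sum_iP_i\circ(R_iX_\tau)$. This proves the second assertion. The group $G$ is then open, and so equals the connected group $\Diff$.
\end{proof}

\section{Concluding Remarks}

For transitive systems defined by differential operators, Lie brackets give exact motions, as they do in finite dimensions. The analytic reason is that all conjugates of the operators lie in one vector bundle of finite rank, so that spanning this bundle survives perturbation. In the primitive case, the only obstructions to controllability are an invariant contact structure or an invariant twisted volume form, and even then the reachable set is identified exactly. Theorem \ref{thm:OMT} also determines the holonomy of the nonholonomic version of Otto's bundle \cite{KL}. If $\eta\in\Diff$ preserves a smooth positive probability measure, the successive images of that measure under the factors of $\eta$ are the vertices of a closed Wasserstein geodesic polygon with holonomy $\eta$. The holonomy group is thus the entire structure group.

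Two limitations remain. We have not treated systems that fail to be transitive, for which the rank of $V$ may jump. Also, we have replaced time-dependent controls by finite compositions of autonomous flows only when the reachable group is $\Diff$. We do not know whether this can be done throughout the setting of Theorem \ref{thm:chow}.

\begin{thebibliography}{99}
\bibitem{McCann} R.~J. McCann. Polar factorization of maps on Riemannian manifolds. \emph{Geom. Funct. Anal.}, 11:589--608, 2001.
\bibitem{Otto} F.~Otto. The geometry of dissipative evolution equations: the porous medium equation. \emph{Comm. Partial Differential Equations}, 26:101--174, 2001.
\bibitem{Ballantine} C.~S. Ballantine. Products of positive definite matrices. III. \emph{J. Algebra}, 10:174--182, 1968.
\bibitem{AG1} M.~Abdelgalil and T.~T. Georgiou. The holonomy of optimal mass transport: the smooth case. arXiv:2608.15585, 2026.
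\bibitem{AG2} M.~Abdelgalil and T.~T. Georgiou. A Ballantine-type factorization of diffeomorphisms. arXiv:2609.06180, 2026.
\bibitem{AC} A.~A. Agrachev and M.~Caponigro. Controllability on the group of diffeomorphisms. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 26:2503--2509, 2009.
\bibitem{AT} S.~Arguill\`ere and E.~Tr\'elat. Sub-Riemannian structures on groups of diffeomorphisms. \emph{J. Inst. Math. Jussieu}, 16:745--785, 2017.
\bibitem{KM} M.~Khajeh Salehani and I.~Markina. Controllability on infinite-dimensional manifolds: a Chow--Rashevsky theorem. \emph{Acta Appl. Math.}, 134:229--246, 2014.
\bibitem{KMP} B.~Kazandjian, O.~Mohsen, and E.~Pozzoli. Preprint on the Lie algebra generated by gradient fields, 2026, as described in \cite{AG1}.
\bibitem{AK} A.~Agrachev and B.~Kazandjian. Approximate controllability on the group of volume-preserving diffeomorphisms. arXiv:2601.16939, 2026.
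\bibitem{Gromov} M.~Gromov. \emph{Partial Differential Relations}. Springer, 1986.
\bibitem{Coron} J.-M. Coron. \emph{Control and Nonlinearity}. American Mathematical Society, 2007.
\bibitem{Sussmann} H.~J. Sussmann. Orbits of families of vector fields and integrability of distributions. \emph{Trans. Amer. Math. Soc.}, 180:171--188, 1973.
\bibitem{Rudakov} A.~N. Rudakov. Irreducible representations of infinite-dimensional Lie algebras of Cartan type. \emph{Math. USSR-Izv.}, 8:836--866, 1974.
\bibitem{Hamilton} R.~S. Hamilton. The inverse function theorem of Nash and Moser. \emph{Bull. Amer. Math. Soc.}, 7:65--222, 1982.
\bibitem{Seeley} R.~T. Seeley. Extension of $C^\infty$ functions defined in a half space. \emph{Proc. Amer. Math. Soc.}, 15:625--626, 1964.
\bibitem{Guillemin} V.~Guillemin. Infinite dimensional primitive Lie algebras. \emph{J. Differential Geom.}, 4:257--282, 1970.
\bibitem{Shnider} S.~Shnider. The classification of real primitive infinite Lie algebras. \emph{J. Differential Geom.}, 4:81--89, 1970.
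\bibitem{MT} T.~Morimoto and N.~Tanaka. The classification of the real primitive infinite Lie algebras. \emph{J. Math. Kyoto Univ.}, 10:207--243, 1970.
\bibitem{Thurston} W.~Thurston. Foliations and groups of diffeomorphisms. \emph{Bull. Amer. Math. Soc.}, 80:304--307, 1974.
\bibitem{Banyaga} A.~Banyaga. \emph{The Structure of Classical Diffeomorphism Groups}. Kluwer, 1997.
\bibitem{FR} A.~Figalli and L.~Rifford. Mass transportation on sub-Riemannian manifolds. \emph{Geom. Funct. Anal.}, 20:124--159, 2010.
\bibitem{Glockner} H.~Gl\"ockner. Measurable regularity properties of infinite-dimensional Lie groups. arXiv:1601.02568.
\bibitem{KL} B.~Khesin and P.~Lee. A nonholonomic Moser theorem and optimal transport. \emph{J. Symplectic Geom.}, 7:381--414, 2009.
\end{thebibliography}

\end{document}
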